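# Cohomological finite generation over an arbitrary noetherian base

Claude

*Autonomous unpublished manuscript*

**Abstract.** Touzé and van der Kallen proved that a linear algebraic group scheme over a field has finitely generated cohomology algebras if and only if it has finitely generated rings of invariants. We prove this for flat affine group schemes of finite type over any noetherian ring. In particular, $\mathrm{GL}_N$ over $\mathbb Z$ and all reductive group schemes have the cohomological finite generation property. More generally, we prove finite generation of the cohomology ring of every adequately affine algebraic stack with affine diagonal that is of finite type over a noetherian ring.

## 1. Introduction

Let $k$ be a commutative noetherian ring and $\mathcal G$ a flat affine group scheme of finite type over $k$. A *$\mathcal G$-algebra over $k$* is a **finitely generated** commutative $k$-algebra $A$ on which $\mathcal G$ acts rationally by $k$-algebra automorphisms. A *finite $A\mathcal G$-module* is a finitely generated $A$-module with a compatible $\mathcal G$-action.

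The group $\mathcal G$ has property (FG) if $A^{\mathcal G}$ is a finitely generated $k$-algebra for every such $A$. It has property (CFG) if the same holds for the rational cohomology algebra $H^*(\mathcal G,A)$. It is *power reductive* [FvdK] if, for every surjection $M\to L$ from a $\mathcal G$-module onto a cyclic $k$-module with trivial action, the map $(S^dM)^{\mathcal G}\to S^dL$ is onto for some $d\ge1$. Reductive group schemes and finite flat group schemes are power reductive [FvdK], [Al, §9].

### Previous results

Property (CFG) was known in the following cases.

* $\mathcal G$ is a finite constant group (Evens [Ev]), or a finite group scheme over a field (Friedlander–Suslin [FS]).
* $k$ is a field and $\mathcal G$ has (FG) (Touzé–van der Kallen [TvdK]).
* $\mathcal G$ is reductive and $k$ is killed by a positive integer (van der Kallen [vdK1]).
* $k$ is any noetherian ring and $\mathcal G$ is $\mathrm{SL}_2$ [vdK2] or finite flat [vdK3]. Lau [La, Prop. 6.5] extended the latter result to finite flat affine groupoids.

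For reductive $\mathcal G$ over a general $k$, van der Kallen [vdK1] showed that each $H^i(\mathcal G,A)$ is a finite $A^{\mathcal G}$-module. For Chevalley groups he reduced (CFG) to a bound on the torsion in $H^*(\mathcal G,A)$ that is uniform in the degree. The extension of [TvdK] to an arbitrary base is proposed in [FvdK] and left open in [vdK1]. To my knowledge it has remained open even for $\mathrm{SL}_N$ over $\mathbb Z$ with $N$ arbitrary.

### New results

**Theorem A.** *Let $\mathcal G$ be a flat affine group scheme of finite type over a noetherian ring $k$. The following are equivalent:*

1. *$\mathcal G$ has (CFG);*
2. *$\mathcal G$ has (FG);*
3. *$\mathcal G$ is power reductive.*

*When they hold, $H^*(\mathcal G,M)$ is a finite $H^*(\mathcal G,A)$-module for every $\mathcal G$-algebra $A$ and every finite $A\mathcal G$-module $M$. In particular, every reductive group scheme over $k$ has (CFG).*

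The new implication is (3)⇒(1). We do not assume that $\mathcal G$ is smooth or that it embeds in some $\mathrm{GL}_N$.

Theorem A is a special case of a statement that involves no group. Following Alper [Al], a noetherian algebraic stack $\mathcal X$ is *adequately affine* if, for every surjection $\mathcal A\to\mathcal B$ of quasi-coherent $\mathcal O_{\mathcal X}$-algebras, every element of $\Gamma(\mathcal X,\mathcal B)$ has a positive power in the image of $\Gamma(\mathcal X,\mathcal A)$.

**Theorem B.** *Let $\mathcal X$ be an adequately affine algebraic stack with affine diagonal, of finite type over a noetherian ring $k$. Then $H^*(\mathcal X,\mathcal O)$ is a finitely generated $k$-algebra. For every coherent sheaf $\mathcal F$, the module $H^*(\mathcal X,\mathcal F)$ is finite over it, and a single positive integer kills $H^{>0}(\mathcal X,\mathcal F)$.*

We pass from $\mathrm{SL}_N$ to Theorem B by the following structure theorem. Its analogue for good moduli spaces is due to Alper, Hall and Rydh [AHR1], [AHR2].

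**Theorem C.** *Let $\mathcal X$ be an adequately affine algebraic stack with affine diagonal. Suppose that $R=\Gamma(\mathcal X,\mathcal O)$ is a complete noetherian local ring and that $\mathcal X$ is of finite type over $R$. Then $\mathcal X\cong[\operatorname{Spec}A/\mathrm{SL}_N]$ for some $N$ and some $\mathrm{SL}_N$-algebra $A$ over $R$.*

### Method

In characteristic $p$, every finite module over any $\mathrm{SL}_N$-algebra becomes acyclic after tensoring with the endomorphisms of a large Steinberg module (§3). The Steinberg module lifts to $\mathbb Z$ and its rank is a power of $p$, so a trace argument bounds the $p$-torsion in all degrees at once. This proves (CFG) for $\mathrm{SL}_N$ (§4).

The same vanishing theorem removes the obstructions to lifting sections and vector bundles to formal neighbourhoods, which gives Theorem C (§§5–6). A noetherian induction then gives Theorems B and A (§7).

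The use of Steinberg modules to lift invariants goes back to [Ha], [CPSvdK] and [FvdK]. The vanishing theorem combines a result of [vdK1] on algebras with good filtration with the Frobenius untwisting used in [TvdK]. We use the theorem of [TvdK] through (Q3) below and do not reprove it.

## 2. Conventions and quoted results

### 2.1. Representations

From now on $G=\mathrm{SL}_N$ over $\mathbb Z$, with $N\ge2$. Unadorned tensor products of modules are over $\mathbb Z$. The Hochschild complex of a $G_k$-module is that of the underlying $G$-module, so we omit the base ring from $H^*(G,-)$. Cohomology commutes with filtered colimits. A module is *acyclic* if its positive-degree cohomology vanishes. Modules that are $\mathbb Q$-vector spaces are acyclic.

A *lattice* is a $G$-module that is free of finite rank over $\mathbb Z$. Every finite subset of a $G$-module lies in the image of a $G$-map from a lattice [Se, §§1.5, 2.2]. We write $\nabla(\lambda)$ for the costandard lattice of dominant highest weight $\lambda$, and $\rho$ for the sum of the fundamental weights.

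If $M$ is a finite $AG$-module, then $A\oplus M$ is a $G$-algebra with $M^2=0$. This *square-zero trick* transfers finiteness and vanishing statements from algebras to modules. For instance, if $H^*(G,A\oplus M)$ is finitely generated, then $H^*(G,M)$ is finite over $H^*(G,A)$.

In (Q1)–(Q3), $k$ is noetherian and $A$ is a $G$-algebra over $k$.

**(Q1)** ([FvdK, §§4–6], extending [Gr] and [Ma].) The Grosshans filtration $0=A_{\le-1}\subset A_{\le0}\subset\cdots$ is an exhaustive filtration by $G_k$-submodules. Its associated graded $\operatorname{gr}A$ is a $G$-algebra over $k$. It is a subalgebra of a $G$-algebra $D$ over $k$, its hull, which as a module has the form
$$D\cong\bigoplus_\lambda\nabla(\lambda)\otimes J_\lambda,\qquad J_\lambda\text{ a $k$-module with trivial action.}\tag{$*$}$$
There is a positive integer $n$ with $nD\subset\operatorname{gr}A$. If $pk=0$ for a prime $p$, then each $x\in D$ satisfies $x^{p^e}\in\operatorname{gr}A$ for some $e$.

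**(Q2)** ([vdK1, Prop. 1.4 and §2], building on [SvdK].) Modules of the form $(*)$ have good Grosshans filtration, and modules with good Grosshans filtration are acyclic. Let $D$ be a $G$-algebra over $k$ with good Grosshans filtration and $Q$ a finite $DG$-module. Then, for all large $n$, the module $Q\otimes\nabla(n\rho)\otimes\nabla(n\rho)$ has good Grosshans filtration and is therefore acyclic.

**(Q3)** ([FvdK, Thm. 3]; [vdK1, §§1, 10], building on [TvdK].) The $k$-algebra $A^G$ is finitely generated. For a finite $AG$-module $M$, each $H^i(G,M)$ is a finite $A^G$-module. If $k$ is killed by a positive integer, then $H^*(G,A)$ is a finitely generated $k$-algebra.

For a prime $p$, put
$$S_r=\nabla((p^r-1)\rho),\qquad E_r=\operatorname{End}_{\mathbb Z}(S_r),\qquad \mathrm{St}_r=S_r/pS_r.$$
Let $G_r$ be the kernel of the $r$-th Frobenius endomorphism of $G_{\mathbb F_p}$, and let $Q\mapsto Q^{[r]}$ denote pullback along that endomorphism. This functor is an equivalence onto the $G_{\mathbb F_p}$-modules on which $G_r$ acts trivially.

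**(Q4)** ([Ja, II.3.17–3.19, II.10.1–10.2].) The Steinberg module $\mathrm{St}_r$ is self-dual, has dimension $p^{rN(N-1)/2}$, and is injective as a $G_r$-module. Moreover $\mathrm{St}_{r+s}\cong\mathrm{St}_r\otimes\mathrm{St}_s^{[r]}$.

The lattice $E_r$ is self-dual. The unit $u:\mathbb Z\to E_r$ and the trace $\operatorname{tr}:E_r\to\mathbb Z$ are $G$-maps. The trace is surjective, and
$$\operatorname{tr}\circ u=p^{rN(N-1)/2}.\tag{2.1}$$

### 2.2. Stacks

All stacks below are noetherian algebraic stacks with affine diagonal. If $U\to\mathcal X$ is an fppf cover by an affine scheme, its Čech nerve consists of affine schemes. Its Čech complex therefore computes the cohomology of quasi-coherent sheaves, with cup products. Hence cohomology commutes with flat extension of the base ring, and the cohomology of $[\operatorname{Spec}A/\mathcal G]$ is Hochschild cohomology.

We use the following results.

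**(S1)** If $\mathcal G$ is power reductive, then $[\operatorname{Spec}A/\mathcal G]$ is adequately affine [FvdK, §2.2]. A stack affine over an adequately affine stack is adequately affine. An adequately affine algebraic space is an affine scheme [Al, Thm. 4.3.1].

**(S2)** [Al, Thm. 6.3.3] If $\mathcal X$ is adequately affine and of finite type over a noetherian ring $k$, then $\Gamma(\mathcal X,\mathcal O)$ is a finitely generated $k$-algebra. For coherent $\mathcal F$, the module $\Gamma(\mathcal X,\mathcal F)$ is finite over it.

**(S3)** [Al, Thm. 5.3.1] If $\mathcal X$ is adequately affine and $\Gamma(\mathcal X,\mathcal O)$ is local, then $\mathcal X$ has a unique closed point, which lies over the maximal ideal. Consequently an open substack containing this point is all of $\mathcal X$, and a coherent sheaf with zero fibre at this point is zero.

**(S4)** [Al, Thm. 8.3.2] An adequately affine stack with quasi-finite separated diagonal has finite inertia.

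**(S5)** (Tannaka duality: [HR, Thm. 1.1]; see [AHR1, §2] for this consequence.) Let $\mathcal Y$ be of finite type over a complete noetherian local ring, and let $\mathcal Y_n$ be the infinitesimal neighbourhoods of a closed substack. If $\operatorname{Coh}(\mathcal Y)\to\varprojlim\operatorname{Coh}(\mathcal Y_n)$ is an equivalence, then every compatible system of morphisms $\mathcal Y_n\to\mathcal X$ extends to a morphism $\mathcal Y\to\mathcal X$.

Following [AHR2], call a stack *fundamental over $k$* if it is isomorphic to $[\operatorname{Spec}A/\mathrm{SL}_N]$ for some $N$ and some $\mathrm{SL}_N$-algebra $A$ over $k$.

## 3. A vanishing theorem

**Theorem 3.1.** *Let $k$ be a noetherian $\mathbb F_p$-algebra, $A$ a $G$-algebra over $k$, and $M$ a finite $AG$-module. Then $M\otimes E_r$ is acyclic for all sufficiently large $r$.*

*Proof.* By the square-zero trick we may assume $M=A$. It suffices to show that $\operatorname{gr}A\otimes E_r$ is acyclic. Indeed, each $A_{\le j}\otimes E_r$ is then acyclic by induction on $j$, and so is their union.

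Let $D$ be the hull in (Q1). Since $D$ is finitely generated, there is a single $q=p^e$, with $e\ge1$, such that $x^q\in\operatorname{gr}A$ for all $x\in D$. Let $\varphi:k\to k$ be the map $c\mapsto c^q$, and put $D'=D\otimes_{k,\varphi}k$. This is again a $G$-algebra over $k$ of the form $(*)$.

If the coaction sends $x\in D$ to $\sum x_j\otimes f_j$ with $f_j\in\mathbb F_p[G]$, then it sends $x^q$ to $\sum x_j^q\otimes f_j^q$. Hence
$$D'^{[e]}\longrightarrow\operatorname{gr}A,\qquad x\otimes c\longmapsto cx^q$$
is a homomorphism of $G$-algebras over $k$. Its image contains the $q$-th power of every element of the finitely generated $k$-algebra $\operatorname{gr}A$. So $\operatorname{gr}A$ is a finite $D'^{[e]}$-module.

The group $G_e$ acts trivially on the noetherian ring $D'^{[e]}$. Thus $(\operatorname{gr}A\otimes E_e)^{G_e}$ is a $G$-stable submodule of the finite $D'^{[e]}$-module $\operatorname{gr}A\otimes E_e$. It follows that
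$$(\operatorname{gr}A\otimes E_e)^{G_e}=Q^{[e]}$$
for a finite $D'G$-module $Q$.

By (Q4), for every $s\ge1$,
$$\operatorname{gr}A\otimes E_{e+s}\cong(\operatorname{gr}A\otimes\mathrm{St}_e\otimes\mathrm{St}_e)\otimes(\mathrm{St}_s\otimes\mathrm{St}_s)^{[e]}.$$
This is a tensor product over the field $\mathbb F_p$ with the $G_e$-injective factor $\mathrm{St}_e$, so it is $G_e$-injective. Its $G_e$-invariants are $(Q\otimes\mathrm{St}_s\otimes\mathrm{St}_s)^{[e]}$. The Hochschild–Serre spectral sequence for $G_e\subset G_{\mathbb F_p}$ therefore gives
$$H^i(G,\operatorname{gr}A\otimes E_{e+s})\cong H^i(G,Q\otimes S_s\otimes S_s).$$
The module $Q$ does not depend on $s$. By (Q2) for $D'$, once $s$ is large the right side vanishes for all $i>0$. ∎

## 4. The group $\mathrm{SL}_N$ over a noetherian ring

**Theorem 4.1.** *Let $k$ be noetherian, $A$ a $G$-algebra over $k$, and $M$ a finite $AG$-module. Then a positive integer kills $H^{>0}(G,M)$, the $k$-algebra $H^*(G,A)$ is finitely generated, and $H^*(G,M)$ is finite over it.*

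*Proof.* By the square-zero trick it suffices to treat $M=A$.

*Step 1: bounded torsion when $A$ is $\mathbb Z$-torsion-free.* Take $n$ and $D$ as in (Q1). Then $(\operatorname{gr}A)[1/n]=D[1/n]$ is acyclic, and hence so is $A[1/n]$. Thus every element of $H^{>0}(G,A)$ is killed by a power of $n$. It remains to bound the $p$-primary torsion for each of the finitely many primes $p$ dividing $n$.

By Theorem 3.1, choose $r$ such that $(A/pA)\otimes E_r$ is acyclic. The exact sequence
$$0\to A\otimes E_r\xrightarrow{\ p\ }A\otimes E_r\to(A/pA)\otimes E_r\to0$$
shows that multiplication by $p$ is surjective on $H^i(G,A\otimes E_r)$ for all $i>0$. These are noetherian $A^G$-modules by (Q3), so multiplication by $p$ is also injective on them.

Let $\xi\in H^i(G,A)$, with $i>0$, be killed by a power of $p$. Then $u_*\xi=0$ in $H^i(G,A\otimes E_r)$. By (2.1),
$$p^{rN(N-1)/2}\,\xi=\operatorname{tr}_*u_*\xi=0.$$
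The exponent is independent of $i$ and $\xi$, as required.

*Step 2: bounded torsion in general.* The $\mathbb Z$-torsion of $A$ is a finitely generated $G$-stable ideal $T$. Put $\bar A=A/T$. By Step 1 there is an integer $m>0$ that kills both $T$ and $H^{>0}(G,\bar A)$. Then $m^2$ kills $H^{>0}(G,A)$.

*Step 3: finite generation.* This now follows from [vdK1, Thm. 10.5]. We give a direct deduction from (Q3).

For $j\ge1$, multiplication by $m^j$ identifies $\bar A$ with $m^jA$. The inclusion $m^{j+1}A\subset m^jA$ then becomes multiplication by $m$ on $\bar A$, so it induces zero on $H^{>0}$.

Taking $j=1$ shows that $H^i(G,m^2A)\to H^i(G,A)$ is zero for $i>0$. Hence the ring homomorphism
$$\alpha:H^*(G,A)\to H^*(G,A/m^2A)$$
is injective in positive degrees.

Taking $j=2$ shows that the composite
$$H^i(G,A/m^3A)\to H^i(G,A/m^2A)\xrightarrow{\ \partial\ }H^{i+1}(G,m^2A)$$
is zero for all $i\ge0$, since it factors through $H^{i+1}(G,m^3A)\to H^{i+1}(G,m^2A)$. So the image of $\alpha$ equals the image of $H^*(G,A/m^3A)$. By (Q3) over $k/m^3k$, this image is a finitely generated $k$-algebra.

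Lift finitely many homogeneous generators of this image to $H^*(G,A)$, and adjoin generators of $A^G$. The subalgebra they generate contains $H^0(G,A)$. It contains every $H^i(G,A)$ with $i>0$ because $\alpha$ is injective there. ∎

Thus Theorem B holds for fundamental stacks.

## 5. Formal modules

**Lemma 5.1.** *Let $\cdots\to M_1\to M_0$ be surjections of $G$-modules, and put $K_n=\ker(M_n\to M_{n-1})$. Suppose that the $G$-module $\bigoplus_{n\ge1}K_n$ underlies a finite $CG$-module, for some $G$-algebra $C$ over a field. Then, for every finite subset $\Sigma\subset M_0$, there are a lattice $W$ and compatible $G$-maps $W\to M_n$ whose image in $M_0$ contains $\Sigma$.*

*Proof.* Choose a lattice $V$ and a map $V\to M_0$ whose image contains $\Sigma$. If the field has characteristic zero, put $W=V$. In characteristic $p$, apply Theorem 3.1 to $\bigoplus K_n\otimes V^\vee$ and put $W=V\otimes E_r$ with $r$ large; the trace gives a surjection $W\to V$.

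In both cases we have a map $W\to M_0$ whose image contains $\Sigma$, and $H^1(G,W^\vee\otimes K_n)=0$ for all $n$. So every map $\operatorname{Hom}_G(W,M_n)\to\operatorname{Hom}_G(W,M_{n-1})$ is surjective, and we can lift step by step. ∎

Let $(R,\mathfrak m)$ be a complete noetherian local ring, $B$ a $G$-algebra over $R$, and $J$ a $G$-stable ideal with $\mathfrak mB\subset J\ne B$.

An *adic module* is a sequence $(M_n)_{n\ge0}$ of finite $(B/J^{n+1})G$-modules with isomorphisms $M_{n+1}/J^{n+1}M_{n+1}\cong M_n$. Adic modules are the coherent sheaves on the formal completion of $[\operatorname{Spec}B/G]$ along $J$. They form an abelian category (see [AHL, §3]): cokernels are computed termwise, and kernels by the Artin–Rees lemma. A finite $BG$-module $M$ has a completion $\widehat M=(M/J^{n+1}M)_n$.

**Proposition 5.2.** *Suppose that $B^G$ is local and finite over $R$. Then $M\mapsto\widehat M$ is an equivalence from finite $BG$-modules to adic modules. In particular,*
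$$M^G\cong\varprojlim_n\,(M/J^nM)^G.\tag{5.1}$$

This contains the $\mathrm{SL}_N$ case of the coherent completeness conjectured in [AHL, Conj. 1.1]. Formula (5.1) is a formal functions theorem of the kind proved in [AHL, §4]. We follow the pattern of Grothendieck's existence theorem, with Lemma 5.1 in place of Serre vanishing.

*Proof.* Let $\mathfrak n$ be the maximal ideal of $B^G$. It contains $J^G$. On finite $B^G$-modules the $\mathfrak n$-adic and $\mathfrak m$-adic topologies agree.

*Claim.* Given $i,c,s\ge0$, the image of $H^i(G,J^nM)\to H^i(G,J^cM)$ lies in $\mathfrak n^sH^i(G,J^cM)$ for all large $n$.

Apply (Q3) to the Rees algebra $\bigoplus_{n\ge0}J^n$ and its finite module $\bigoplus_{n\ge c}J^nM$. The graded algebra $\Lambda=\bigoplus(J^n)^G$ is generated in degrees at most some $\delta\ge1$. The $\Lambda$-module $\bigoplus_{n\ge c}H^i(G,J^nM)$ is generated in degrees at most some $e$.

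An element of degree $n\ge e+s\delta$ is therefore a sum of products $a_1\cdots a_th$, where $h$ is a module generator, the $a_j\in\Lambda$ are homogeneous, and at least $s$ of them have positive degree. The image of such a product in $H^i(G,J^cM)$ is the product of the $a_j$, viewed in $B^G$, with the image of $h$. The $a_j$ of positive degree lie in $J^G\subset\mathfrak n$. This proves the claim.

*Proof of (5.1).* The claim for $i=1$ and Krull's intersection theorem give $\varprojlim H^1(G,J^nM)=0$. The claim for $i=c=0$, together with $\mathfrak m^nM^G\subset(J^nM)^G$, shows that the submodules $(J^nM)^G$ define the $\mathfrak m$-adic topology on $M^G$. This finite $R$-module is complete. Taking the inverse limit of
$$0\to M^G/(J^nM)^G\to(M/J^nM)^G\to H^1(G,J^nM)$$
gives (5.1).

*Full faithfulness.* For a lattice $V$, formula (5.1) for $V^\vee\otimes M$ says that
$$\operatorname{Hom}(B\otimes V,M)\cong\operatorname{Hom}(\widehat{B\otimes V},\widehat M).$$
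Every finite $BG$-module $M'$ has a presentation $B\otimes V_1\to B\otimes V_0\to M'\to0$ with lattices $V_0,V_1$. Left exactness of $\operatorname{Hom}$ gives $\operatorname{Hom}(M',M)\cong\operatorname{Hom}(\widehat{M'},\widehat M)$.

*Essential surjectivity.* Let $(M_n)$ be an adic module. The kernel of $M_n\to M_{n-1}$ is $J^nM_n$. The sum $\bigoplus_{n\ge0}J^nM_n$ is generated by $M_0$ as a module over $\bigoplus J^n/J^{n+1}$, which is a $G$-algebra over $R/\mathfrak m$. Its positive part is therefore a finite module.

Lemma 5.1 gives compatible maps $B\otimes W\to M_n$ that are surjective for $n=0$. They are surjective for all $n$, since $J$ acts nilpotently on $M_n$. Apply the same argument to the kernel of $\widehat{B\otimes W}\to(M_n)$. This exhibits $(M_n)$ as the cokernel of a morphism $\widehat{B\otimes W'}\to\widehat{B\otimes W}$. By full faithfulness this morphism comes from a map $B\otimes W'\to B\otimes W$, whose cokernel has completion $(M_n)$. ∎

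## 6. Proof of Theorem C

We deform a presentation of the residual gerbe, algebraize the result, and apply Tannaka duality. This is the strategy of [AHR1], [AHR2]. Theorem 3.1 replaces their hypothesis of linear reductivity.

Call a vector bundle *faithful* if the stabilizer group scheme of each field-valued point acts faithfully on its fibre. If $\mathcal E$ has rank $N-1\ge1$, then $\mathcal E\oplus(\det\mathcal E)^{-1}$ has trivialized determinant. It therefore defines an $\mathrm{SL}_N$-torsor $P(\mathcal E)$, compatibly with pullback.

**Lemma 6.1.** *Let $\mathcal Z$ be adequately affine and of finite type over a noetherian ring, and let $\mathcal E$ be a faithful vector bundle of rank $N-1\ge1$ on $\mathcal Z$. Then $P(\mathcal E)$ is an affine scheme, so $\mathcal Z=[P(\mathcal E)/\mathrm{SL}_N]$ is fundamental.*

*Proof.* The stack $P(\mathcal E)$ has trivial stabilizers, so it is an algebraic space. It is affine over $\mathcal Z$. Now apply (S1). ∎

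Let $\mathcal X$ and $R$ be as in Theorem C, with maximal ideal $\mathfrak m$ and residue field $\kappa$. Let $x$ be the unique closed point of $\mathcal X$. Let $\mathcal X_0$ be the reduced closed substack supported at $x$, with ideal $\mathcal I\supset\mathfrak m\mathcal O_{\mathcal X}$. Let $\mathcal X_n$ be defined by $\mathcal I^{n+1}$, and put $\operatorname{gr}\mathcal O=\bigoplus_{n\ge0}\mathcal I^n/\mathcal I^{n+1}$. All the $\mathcal X_n$ are adequately affine.

We will use that a nonzero finite $R$-algebra with no nontrivial idempotents is local.

### Step 1. The stack $\mathcal X_0$ is fundamental over $\kappa$

The stack $\mathcal X_0$ is the residual gerbe at $x$ [LMB, §11], so it is a gerbe over a field $\kappa'=\Gamma(\mathcal X_0,\mathcal O)$. Being of finite type over $\kappa$, it has a point over a finite extension $L$ of $\kappa$, and $\kappa\subset\kappa'\subset L$. Thus $\mathcal X_0\otimes_{\kappa'}L$ is the classifying stack of an affine group scheme of finite type over $L$.

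A faithful representation of this group gives a faithful vector bundle $\mathcal V$ of positive rank. The projection $\pi:\mathcal X_0\otimes_{\kappa'}L\to\mathcal X_0$ is finite, flat, surjective and stabilizer-preserving. The map $\pi^*\pi_*\mathcal V\to\mathcal V$ is surjective, so $\pi_*\mathcal V$ is a faithful vector bundle. By Lemma 6.1,
$$\mathcal X_0\cong[\operatorname{Spec}C/\mathrm{SL}_{N_0}]$$
for an $\mathrm{SL}_{N_0}$-algebra $C$ over $\kappa$.

### Step 2. Compatible presentations of the $\mathcal X_n$

The finite type $\mathcal O_{\mathcal X_0}$-algebra $\operatorname{gr}\mathcal O$ corresponds to an $\mathrm{SL}_{N_0}$-algebra $C'$ over $\kappa$. Let $V=\mathbb Z^{N_0}\oplus\mathbb Z$ be the sum of the standard and the trivial lattice. Choose a nonzero lattice $S$ such that
$$C'\otimes\operatorname{End}(V)\otimes\operatorname{End}(S)$$
is acyclic. If $\kappa$ has characteristic zero, take $S=\mathbb Z$. Otherwise, by Theorem 3.1, take $S=S_r$ with $r$ large.

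Let $\mathcal E_0$ be the vector bundle on $\mathcal X_0$ associated with $V\otimes S=(\mathbb Z^{N_0}\otimes S)\oplus S$. It is faithful, because a group element acting trivially on both summands acts trivially on the standard representation. By construction,
$$H^2(\mathcal X_0,\mathcal End(\mathcal E_0)\otimes\mathcal I^n/\mathcal I^{n+1})=0\qquad\text{for all }n\ge1.$$
This group contains the obstruction to extending to $\mathcal X_n$ a vector bundle on $\mathcal X_{n-1}$ that restricts to $\mathcal E_0$ [Il, IV.3.1]. So $\mathcal E_0$ extends to a compatible system of vector bundles $\mathcal E_n$ on $\mathcal X_n$. They are faithful, since $\mathcal X_n$ and $\mathcal X_0$ have the same field-valued points and stabilizers.

Put $N=1+\operatorname{rank}\mathcal E_0$ and $G=\mathrm{SL}_N$. Lemma 6.1 gives compatible presentations
$$\mathcal X_n=[\operatorname{Spec}A_n/G].$$
If $I_n=\ker(A_n\to A_0)$, then $A_n/I_n^{j+1}=A_j$ for $0\le j\le n$. The algebra $\bigoplus_{n\ge0}I_n^n$ corresponds to $\operatorname{gr}\mathcal O$ in the new presentation of $\mathcal X_0$, so it is a $G$-algebra over $\kappa$.

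### Step 3. The ring $R'=\varprojlim A_n^G$ is local and finite over $R$

We have $A_n^G=\Gamma(\mathcal X_n,\mathcal O)$. An element of $R'$ is a unit exactly when its image in the field $A_0^G=\kappa'$ is nonzero. So $R'$ is local.

Put $\mathfrak a_n=\Gamma(\mathcal X,\mathcal I^n)\subset R$. Apply (S2) to the relative spectrum of $\bigoplus\mathcal I^n$ over $\mathcal X$. It shows that $\Lambda=\bigoplus\mathfrak a_n$ is a finitely generated $R$-algebra and that $\Gamma(\mathcal X,\operatorname{gr}\mathcal O)$ is a finite $\Lambda$-module. Since $\mathfrak a_n\subset\mathfrak m$ for $n\ge1$, finite generation implies that $\mathfrak a_n\subset\mathfrak m^{\lceil n/\delta\rceil}$ for some fixed $\delta\ge1$.

Filter $R'$ by $F^0=R'$ and $F^n=\ker(R'\to A_{n-1}^G)$. Then $\bigcap F^n=0$ and $\mathfrak a_nF^j\subset F^{n+j}$. The module $\bigoplus F^n/F^{n+1}$ is a $\Lambda$-submodule of $\Gamma(\mathcal X,\operatorname{gr}\mathcal O)$, so it is finite. Choose finitely many $y_j\in F^{n_j}$ lifting homogeneous generators.

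Given $y\in R'$, we can successively choose $a_{j,n}\in\mathfrak a_{n-n_j}$, with $a_{j,n}=0$ for $n<n_j$, such that
$$y-\sum_j\sum_{n<l}a_{j,n}y_j\in F^l\qquad\text{for all }l.$$
The series $a_j=\sum_na_{j,n}$ converge in $R$. For $l\ge n_j$ the tail $\sum_{n\ge l}a_{j,n}$ lies in $\mathfrak a_{l-n_j}$, since ideals of $R$ are closed. Hence $y-\sum a_jy_j\in\bigcap F^l=0$. So the $y_j$ generate $R'$ as an $R$-module.

### Step 4. Algebraization

Apply Lemma 5.1 to the tower $(A_n)_{n\ge1}$; its kernels form the ideal $\bigoplus_{n\ge2}I_n^n$ of a $G$-algebra over $\kappa$. We obtain a lattice $W$ and compatible maps $W\to A_n$ whose image generates the $R$-algebra $A_1$.

Put $P=\operatorname{Sym}_R(R\otimes W)$. Each map $P\to A_n$ is surjective, because it is surjective modulo the square of the nilpotent ideal $I_n$.

Let $\mathfrak b=\ker(P^G\to R')$ and $B=P/\mathfrak bP$. The maps $P\to A_n$ factor through $B$. The ring $P^G/\mathfrak b\subset R'$ is finite over $R$ and local. By (S1), every element of $B^G$ has a power in the image of $P^G/\mathfrak b$. So the finitely generated $R$-algebra $B^G$ is integral over $R$, hence finite. Its idempotents lie in the image of the local ring $P^G/\mathfrak b$, so $B^G$ is local.

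Let $J=\ker(B\to A_0)$. It maps onto $I_n$ in $A_n$. Thus $(A_n)$ is an adic module for $(B,J)$, and it is a quotient of $\widehat B$. By Proposition 5.2 there is a quotient $A$ of $B$ by a $G$-stable ideal with
$$A/J^{n+1}A=A_n\qquad\text{for all }n.$$
By (5.1), $A^G=R'$. So Proposition 5.2 also applies to $(A,JA)$.

Put $\mathcal Y=[\operatorname{Spec}A/G]$. Let $\mathcal J$ be the ideal sheaf given by $JA$, and let $\mathcal Y_n=[\operatorname{Spec}A_n/G]$. By (S3), $\mathcal Y$ has a unique closed point $y$, which is the point of $\mathcal Y_0$.

By (S5), the maps $\mathcal Y_n\cong\mathcal X_n\subset\mathcal X$ extend to a morphism
$$f:\mathcal Y\to\mathcal X.$$
It is a morphism over $R$, since the induced map $R\to A^G=\varprojlim A_n^G$ is the structure map at each level. In particular $f$ is of finite type.

### Step 5. The morphism $f$ is an isomorphism

This step is a version of Luna's fundamental lemma; compare [AHR2].

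Since $f$ identifies $\mathcal Y_0\subset\mathcal Y_1$ with $\mathcal X_0\subset\mathcal X_1$, we have $\mathcal I\mathcal O_{\mathcal Y}+\mathcal J^2=\mathcal J$. By (S3) applied to $\mathcal J/\mathcal I\mathcal O_{\mathcal Y}$, it follows that $\mathcal I\mathcal O_{\mathcal Y}=\mathcal J$. Thus
$$\mathcal Y\times_{\mathcal X}\mathcal X_n\to\mathcal X_n\quad\text{is an isomorphism for every }n.\tag{6.1}$$

*The morphism $f$ is affine.* Let $K\to\mathcal Y$ be the relative inertia group of $f$. It is affine and of finite type over $\mathcal Y$, and it is trivial over $\mathcal Y_0$. The conormal sheaf of its identity section is coherent with zero fibre at $y$, so it vanishes. Hence $K\to\mathcal Y$ is unramified, and therefore quasi-finite.

Let $U\to\mathcal X$ be a smooth cover by an affine scheme. This morphism is affine because $\mathcal X$ has affine diagonal. So $\mathcal Y_U=\mathcal Y\times_{\mathcal X}U$ is affine over $\mathcal Y$, and hence adequately affine. The inertia of $\mathcal Y_U$ is the pullback of $K$, so the diagonal of $\mathcal Y_U$ is affine and quasi-finite.

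By (S4) and descent, $K\to\mathcal Y$ is finite. Its augmentation ideal is then a coherent sheaf on $\mathcal Y$ with zero fibre at $y$. So $K$ is trivial. Thus $\mathcal Y_U$ is an adequately affine algebraic space, hence an affine scheme, and $f$ is affine.

*The morphism $f$ is étale.* By (6.1), the finite type morphism $\mathcal Y_U\to U$ induces isomorphisms of completed local rings at all points over $y$. It is therefore étale at these points. The étale locus of $f$ is open and contains $y$, so it is all of $\mathcal Y$.

*The morphism $f$ is finite.* By Zariski's main theorem [LMB, Thm. 16.5], $f$ factors as
$$\mathcal Y\xrightarrow{\ j\ }\overline{\mathcal Y}\xrightarrow{\ g\ }\mathcal X,$$
where $j$ is an open immersion, $g$ is finite, and $\mathcal O_{\overline{\mathcal Y}}\to j_*\mathcal O_{\mathcal Y}$ is injective.

The stack $\overline{\mathcal Y}$ is adequately affine. Its ring of global functions is an $R$-subalgebra of $R'$, so it is local. Hence $\overline{\mathcal Y}$ has a unique closed point. The fibre $g^{-1}(x)$ is closed and discrete, so $j(y)$ is that closed point. By (S3), $j$ is an isomorphism.

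So $f$ is finite étale. It has degree one at $x$ by (6.1), and hence everywhere by (S3). Therefore $f$ is an isomorphism, which proves Theorem C. ∎

## 7. Proofs of Theorems B and A

### Proof of Theorem B

By (S2), $R=\Gamma(\mathcal X,\mathcal O)$ is finitely generated over $k$, so we may work over $R$. Let $H=H^{\mathrm{even}}(\mathcal X,\mathcal O)$, a commutative graded $R$-algebra. Recall that the even part of a finitely generated graded-commutative algebra is finitely generated, and that the whole algebra is finite over it.

For a prime $\mathfrak p\subset R$, the stack $\mathcal X\otimes_R\widehat{R_{\mathfrak p}}$ is adequately affine. Its ring of global functions is $\widehat{R_{\mathfrak p}}$ by flat base change. By Theorem C it is fundamental. This has two consequences.

**(a)** For coherent $\mathcal F$ and every prime $\mathfrak p$, the module $H^*(\mathcal X,\mathcal F)_{\mathfrak p}$ is finite over $H_{\mathfrak p}$. Each $H^i(\mathcal X,\mathcal F)_{\mathfrak p}$ is finite over $R_{\mathfrak p}$, and it is $\mathbb Z$-torsion for $i>0$. Indeed, Theorem 4.1 and (Q3) give these statements after the faithfully flat extension $R_{\mathfrak p}\to\widehat{R_{\mathfrak p}}$, and they descend.

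**(b)** For every prime $\mathfrak p$ there is $t\in R\setminus\mathfrak p$ such that $\mathcal X\otimes_R(R/\mathfrak p)[1/t]$ is fundamental. Indeed, the fibre of $\mathcal X$ over $\mathfrak p$ is closed in $\mathcal X\otimes_R\widehat{R_{\mathfrak p}}$, so it admits an affine morphism to some $B\mathrm{SL}_N$. This morphism and its affineness spread out over some $(R/\mathfrak p)[1/t]$ by the standard limit theorems [Ry, App. B].

Call a coherent sheaf $\mathcal F$ *good* if $H^*(\mathcal X,\mathcal F)$ is finite over some finitely generated graded $R$-subalgebra of $H$. Such subalgebras are noetherian, and any two lie in a third. By the long exact sequence, an extension of good sheaves is good. We show that every coherent sheaf is good.

Suppose not. Choose an ideal $\mathfrak p\subset R$ that is maximal among the ideals killing some coherent sheaf that is not good, and let $\mathcal F$ be such a sheaf.

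The ideal $\mathfrak p$ is proper. It is also prime. For if $ab\in\mathfrak p$ with $a,b\notin\mathfrak p$, then $a\mathcal F$ is killed by $\mathfrak p+(b)$ and $\mathcal F/a\mathcal F$ by $\mathfrak p+(a)$. Both would be good, and so would $\mathcal F$.

Choose $t$ as in (b). The $t$-power torsion subsheaf of $\mathcal F$ is killed by $\mathfrak p+(t^n)$ for some $n$, so it is good. After dividing by it, we may assume that $t$ is injective on $\mathcal F$. Put $M=H^*(\mathcal X,\mathcal F)$.

*The module $M/tM$.* It embeds in $H^*(\mathcal X,\mathcal F/t\mathcal F)$, and $\mathcal F/t\mathcal F$ is good. So $M/tM$ is finite over a finitely generated graded subalgebra $S\subset H$.

*The module $M[1/t]$.* Put $H'=H^{\mathrm{even}}(\mathcal X,\mathcal O/\mathfrak p\mathcal O)$. By (b) and Theorem 4.1, $H'[1/t]$ is a finitely generated $R[1/t]$-algebra and $M[1/t]$ is finite over it.

By (a), $H'_{\mathfrak q}$ is finite over $H_{\mathfrak q}$ for every prime $\mathfrak q$ of $R$. This implies that $H'$ is integral over $H$. Indeed, for $z\in H'$, a relation $z^n\in\sum_{i<n}Hz^i$ holds on a neighbourhood of each $\mathfrak q$ for some $n$, and then for all larger $n$. By quasi-compactness one $n$ works on all of $\operatorname{Spec}R$.

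Choose finitely many elements of $H'$ that generate $H'[1/t]$ over $R[1/t]$. Enlarge $S$ to contain the homogeneous components of the coefficients of integral equations for these elements. Then $H'[1/t]$ is finite over $S[1/t]$, and hence so is $M[1/t]$.

*Conclusion.* We can now choose a finitely generated graded $S$-submodule $M'\subset M$ with
$$M'+tM=M\qquad\text{and}\qquad M'[1/t]=M[1/t].$$
The quotient $Q=M/M'$ satisfies $tQ=Q$ and $Q[1/t]=0$. By (a), each $Q^i_{\mathfrak q}$ is finite over $R_{\mathfrak q}$. It is therefore killed by a power of $t$, and since $tQ=Q$ it is zero. So $M=M'$ and $\mathcal F$ is good, a contradiction.

Thus every coherent sheaf is good. For $\mathcal F=\mathcal O$ this shows that $H^*(\mathcal X,\mathcal O)$ is finitely generated. For general $\mathcal F$ it shows that $H^*(\mathcal X,\mathcal F)$ is a noetherian module over this algebra. The submodule $H^{>0}(\mathcal X,\mathcal F)$ is finitely generated, and it is $\mathbb Z$-torsion by (a). So one positive integer kills it. ∎

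### Proof of Theorem A

The implication (1)⇒(2) is immediate.

The implication (2)⇒(3) is known; we recall the argument. Let $J$ be a stable ideal in a $\mathcal G$-algebra $A$. Property (FG) for the square-zero extension $A\oplus A/J$ shows that $(A/J)^{\mathcal G}$ is finite over $A^{\mathcal G}$, hence integral over it. This is property (Int), which is equivalent to power reductivity by [FvdK, §2.4].

For (3)⇒(1), let $A$ be a $\mathcal G$-algebra over $k$. Since $\mathcal G$ is flat, affine and of finite presentation, $\mathcal X=[\operatorname{Spec}A/\mathcal G]$ is an algebraic stack [LMB, §10]. It is of finite type over $k$, has affine diagonal, and is adequately affine by (S1). Its coherent sheaves are the finite $A\mathcal G$-modules, and their cohomology is rational $\mathcal G$-cohomology. Theorem B gives (CFG) and the assertion about modules. ∎
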